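\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dk}{\bar d}
\DeclareMathOperator{\dv}{div}

\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{The binding energy of many bosons with\\ a contact interaction in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the binding energy of $N$ planar bosons with an attractive contact
interaction is $(8.567\ldots)^N$ times that of a pair, up to a factor polynomial
in $N$. This is the growth rate predicted by Hammer and Son. The proof sums the
collision local time of each pair exactly and controls the remainder by trading
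local time for a singular drift. As an application we find the exact doubly
exponential rate of growth of the moments of the critical two-dimensional
stochastic heat flow.
\end{abstract}

\cite{DFT94} and \cite{DR04} construct the Hamiltonian of $N$ particles in the
plane which attract each other only on contact. It is formally
\[
H_N=-\tfrac12\Delta-\beta\sum_{i<j}\delta(x_i-x_j),\qquad x_1,\dots,x_N\in\R^2,
\]
with an infinitesimal coupling $\beta$. Its semigroup describes $N$ Brownian
motions tilted by their renormalised collision local times. By \cite{GQT21}, the
same semigroup gives the moments of the two-dimensional stochastic heat equation
at criticality, whose limit is the stochastic heat flow of \cite{CSZ23}.

These constructions leave open the size of the binding energy
$\cE_N=-\inf\operatorname{spec}H_N$. They give only $\cE_N\le e^{CN^2}\cE_2$.
On physical grounds \cite{Raj99} predicted exponential growth, and \cite{HS04}
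predicted the rate, $\cE_{N+1}/\cE_N\to8.567\ldots$; see \cite{BP18} for numerical
support. This number is $e^{\kappa}$, where $\kappa=8\pi/a_*$ and
$a_*=11.70\ldots$ is the mass of the Townes soliton. We prove that
\begin{equation}\label{e:main}
\log(\cE_N/\cE_2)=\kappa N+O(\log N),
\end{equation}
and deduce that the $N$th moment of the stochastic heat flow is
$\exp\exp\{\kappa N+O(\log N)\}$.

The obstacle is that the local time term is not controlled by the kinetic
energy. Papaspiliopoulos, Roberts and Taylor \cite{PRT16} meet an unbounded local
time when simulating a scalar diffusion whose drift has a jump. They exchange the
jump for a local time by the It\^o--Tanaka formula, absorb that term exactly into
the reference process, and are left with a bounded remainder. Our argument resembles
theirs in two ways. First, repeated collisions of one pair are absorbed exactly. This
resummation is standard for $H_N$, and it leaves an operator $K$ which records
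changes of partner. The new step is to find the norm of $K$ up to $O(\log N)$.
For this we write the smoothed local time as the
divergence of a singular drift and integrate by parts, which resembles their
exchange run backwards. In the plane the
integral of the square of that drift diverges only logarithmically.

The closest work known to us is that of \cite{GN25}. Using the Gaussian free
field on Feynman diagrams, they bound the moments of the heat flow below by
$\exp(e^{cN})$ for some $c>0$, against the known upper bound $\exp(e^{CN^2})$.
We close this gap and identify the constant. For smooth attractive potentials of
shrinking range, the role of $a_*$ as a stability threshold is established in
\cite{LNR17,NR20,JV25}. Our device of revealing the particles one at a time comes
from the information-theoretic de Finetti theorem of \cite{BH17}, which
\cite{NR20} apply to Bose gases; we use it with Fisher information in place of
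entropy. We do not remove the error term in (\ref{e:main}). Thus the
Hammer--Son ratio is obtained as the limit of $(\cE_N/\cE_2)^{1/N}$, and
convergence of the individual ratios $\cE_{N+1}/\cE_N$ is not proved here.

\section{Derivation of the bounds}\label{s:derive}

Throughout, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2$, and
$P_t=e^{t\Delta/2}$ in any dimension. We write
$p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $\dk k=dk/(2\pi)^2$ on $\R^2$. The letters
$c,C$ denote positive constants which may change from line to line. They are
absolute until Section \ref{s:ex}. The bounds rest on two published results.

\begin{fact}[\cite{Wei83,BL83}]\label{f:GN}
Let $W\in H^1(\R^2)$ be the positive radial solution of $-\Delta W+W=W^3$, and let
$a_*=\|W\|^2$. Then $W$ is smooth and radially decreasing, $W$ and $\nabla W$ decay
exponentially, and
\begin{equation}\label{e:GN}
\int u^4\le\frac{2}{a_*}\|\nabla u\|^2\|u\|^2,\qquad u\in H^1(\R^2),
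\end{equation}
with equality for $u=W$.
\end{fact}

For a pair $\alpha=\{i,j\}$, let $S_\alpha$ restrict a function on $(\R^2)^N$ to
the set $x_i=x_j$. We regard the result as a function of $(z,y)$, where $z$ is the
common position and $y$ lists the other $n=N-2$ positions. The adjoint
$S_\alpha^*$ multiplies by $\delta(x_i-x_j)$. On functions of $(z,y)$ define
\[
T=-\tfrac14\Delta_z-\tfrac12\Delta_y,\qquad J_t=4\pi j(t)e^{-tT},\qquad
j(t)=\int_0^\infty\frac{e^{\theta w}t^{w-1}}{\Gamma(w)}\,dw .
\]

\begin{fact}[\cite{GQT21}]\label{f:GQT}
Let $\Phi$ be the convolution of a smooth compactly supported probability density
with its reflection, and let
$\beta_\epsilon=2\pi|\log\epsilon|^{-1}+b|\log\epsilon|^{-2}$. As
$\epsilon\to0$, the operators
$-\frac12\Delta-\beta_\epsilon\sum_{i<j}\epsilon^{-2}\Phi((x_i-x_j)/\epsilon)$
converge in the norm resolvent sense to a self-adjoint operator $H_N$ which is
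bounded below. The limit depends on $(\Phi,b)$ through one parameter
$\theta\in\R$, and $Q_t=e^{-tH_N}$ is given by
\begin{equation}\label{e:series}
Q=P+\sum_{m\ge0}\ \sum_{\alpha_0,\dots,\alpha_m}
(PS^*_{\alpha_0})*J*(S_{\alpha_0}PS^*_{\alpha_1})*J*\cdots*J*(S_{\alpha_m}P).
\end{equation}
Here $*$ is convolution in time, $J$ occurs $m+1$ times, and consecutive pairs
are distinct.
\end{fact}

Each factor $J$ is the exact contribution of an uninterrupted run of collisions
of one pair. We have $\cE_2=e^\theta$, and Brownian scaling in (\ref{e:series})
shows that $\cE_N/\cE_2$ does not depend on $\theta$. All kernels in
(\ref{e:series}) are nonnegative, so sums and integrals may be interchanged on
nonnegative functions.

Let $f\ge0$ be a symmetric function in $L^2((\R^2)^N)$. Put $F(t)=\la f,Q_tf\ra$,
and let $F_m(t)$ be the contribution to $F(t)$ of the $m$th term of the sum in
(\ref{e:series}). For $\lambda>e^\theta$ write $S=S_{\{1,2\}}$ and
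\[
G=(\lambda-\tfrac12\Delta)^{-1},\qquad
D=\frac{\log(T+\lambda)-\theta}{4\pi},\qquad
K=\sum_{\alpha\ne\{1,2\}}SGS_\alpha^* .
\]
We let $D$ and $K$ act on square integrable functions $\xi(z,y)$ which are
symmetric in $y$. On this space $K$ is symmetric. By (\ref{a:j}) the Laplace
transform of $J$ is $D^{-1}$, and so
\begin{equation}\label{e:laplace}
\hat F_m(\lambda):=\int_0^\infty e^{-\lambda t}F_m(t)\,dt
=\binom N2\la SGf,\,D^{-1}(KD^{-1})^mSGf\ra .
\end{equation}
Moreover $\|SG\|^2\le(4\pi\lambda)^{-1}$ by (\ref{a:int}). The behaviour of the
series is therefore decided by the size of $K$ relative to $D$. We can now state
the main result, in which $\chi$ is the indicator of the unit disc.

\begin{framed}
\begin{theorem}\label{t:main}
Let $\kappa=8\pi/a_*$. There are absolute constants $c_0,C,N_0$ such that
\begin{equation}\label{e:thm}
c_0N^{-1}e^{\kappa N}\le\cE_N/\cE_2\le N^Ce^{\kappa N},\qquad N\ge N_0 .
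\end{equation}
Moreover, for every $t>0$ and $\theta\in\R$, and all $N$ large enough in terms of
$t$ and $\theta$, the function $f=\chi^{\otimes N}$ satisfies
\begin{equation}\label{e:thm2}
\la f,Q_tf\ra\ge\exp\{c_0\,t\,N^{-1}e^{\theta+\kappa N}\}\,\|f\|^2 .
\end{equation}
\end{theorem}
\end{framed}

There are two tasks. The main one, carried out in Section \ref{s:K}, is to show
that for all large $N$ and all $\lambda>0$
\begin{equation}\label{e:K}
\|K\|\le\frac{2N}{a_*}+C\log N .
\end{equation}
This gives the upper bound in (\ref{e:thm}), as follows. If
$\log\lambda-\theta$ exceeds $4\pi$ times the right side of (\ref{e:K}), then
$\|KD^{-1}\|<1$. By (\ref{e:laplace}),
$\int_0^\infty e^{-\lambda t}\la f,Q_tf\ra dt$ is then finite for symmetric
$f\ge0$. It is finite for every $f\in L^2$, because $|f|$ is dominated by the sum
of its permutations. By the spectral theorem, $\cE_N\le\lambda$.

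The other task is to prove (\ref{e:thm2}), which we do next. Since
$\la f,Q_tf\ra\le e^{t\cE_N}\|f\|^2$, the case $t=1$, $\theta=0$ of
(\ref{e:thm2}) gives the lower bound in (\ref{e:thm}).

\subsection{The lower bound}

Fix $t$ and $\theta$, take $N$ large, and set
$\lambda=c_0N^{-1}e^{\theta+\kappa N}$, with $c_0$ to be chosen. Let $U$ be the
positive part of $W-W|_{|x|=N}$, normalised so that $\|U\|=1$, and put
$\tau=\frac12\|\nabla U\|^2$ and $A=\int U^4$. By Fact \ref{f:GN}, $\tau$, $A$ and
$\sup U$ lie between absolute positive constants, and
$A/2\tau=2/a_*+O(e^{-cN})$. Our trial function is
\[
\xi(z,y)=u(z)^2\prod_{i=1}^nu(y_i),\qquad u(x)=\sqrt\lambda\,U(\sqrt\lambda\,x),
\]
for which $\|\xi\|^2=\lambda A$.

All terms of $\la\xi,K\xi\ra$ are nonnegative, so we may keep only the
$\binom n2$ pairs disjoint from $\{1,2\}$. For these the heat semigroup
factorises, and after scaling
\[
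\la\xi,K\xi\ra\ge\binom n2\lambda\int_0^\infty e^{-s}
\Big(\int U^2(P_sU)^2\Big)^2\la U,P_sU\ra^{N-4}\,ds .
\]
Jensen's inequality gives $\la U,P_sU\ra\ge e^{-\tau s}$. Also
\[
\int U^2(P_sU)^2\ge A-2\la U^3,U-P_sU\ra\ge A-s\|\nabla(U^3)\|\,\|\nabla U\| ,
\]
so the square of the left side is at least $A^2(1-Cs)$. Hence
\begin{equation}\label{e:Klow}
\frac{\la\xi,K\xi\ra}{\|\xi\|^2}\ge\binom n2A
\Big\{\frac1{1+N\tau}-\frac C{(1+N\tau)^2}\Big\}\ge\frac{2N}{a_*}-C .
\end{equation}
On the other hand $\la\xi,T\xi\ra\le CN\lambda\|\xi\|^2$, and concavity of the
logarithm gives
\begin{equation}\label{e:Dup}
\frac{\la\xi,D\xi\ra}{\|\xi\|^2}\le\frac{\log(CN\lambda)-\theta}{4\pi}
=\frac{2N}{a_*}+\frac{\log(Cc_0)}{4\pi} .
\end{equation}
Choose the absolute constant $c_0$ so small that the right side of (\ref{e:Klow})
exceeds that of (\ref{e:Dup}) by at least $1$. The latter is then at most $N$, so
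\begin{equation}\label{e:ratio}
\la\xi,K\xi\ra\ge(1+N^{-1})\la\xi,D\xi\ra .
\end{equation}

We now compare $\xi$ with $f=\chi^{\otimes N}$. For large $N$ we have
$\xi\le e^{CN^2}$, and $\xi$ vanishes unless all its arguments lie in the disc of
radius $1/2$. On that set $h=D^{-1}SGf$ is at least $e^{-CN}$, by (\ref{a:h}).
Thus $h\ge e^{-CN^2}\xi$. Put $B=D^{-1/2}KD^{-1/2}$ and $g=D^{1/2}\xi$, so that
$\|g\|\ge1$ for large $N$. As $K$ and $D^{-1}$ have nonnegative kernels,
(\ref{e:laplace}) gives, for even $m\ge2$,
\[
\hat F_m(\lambda)\ge\la h,K(D^{-1}K)^{m-1}h\ra\ge e^{-CN^2}\la g,B^mg\ra
\ge e^{-CN^2}(1+N^{-1})^m .
\]
The last step is Jensen's inequality for the spectral measure of $B$, with
(\ref{e:ratio}). Take $m=2N^4$. Then $\hat F_m(\lambda)\ge e^{N^3}$ for large $N$.

Almost none of this mass comes from times after $t$. With $\lambda/2$ in place of
$\lambda$ we have $D\ge N/a_*$ and, by (\ref{e:K}), $\|K\|\le3N/a_*$. So
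(\ref{e:laplace}) gives $\hat F_m(\lambda/2)\le3^m\|f\|^2=3^m\pi^N$. Since
$\lambda$ is exponentially large in $N$,
\[
\int_t^\infty e^{-\lambda s}F_m(s)\,ds\le e^{-\lambda t/2}\,3^m\pi^N\le1 .
\]
Therefore $\int_0^te^{-\lambda s}F(s)\,ds\ge e^{N^3}-1>tF(0)$, and
$F(s)\ge e^{\lambda s}F(0)$ for some $s\in(0,t]$. Jensen's inequality for the
spectral measure of $H_N$ now yields
$F(t)/F(0)\ge(F(s)/F(0))^{t/s}\ge e^{\lambda t}$, which is (\ref{e:thm2}).

\section{Estimates for collisions with a change of partner}\label{s:K}

This section proves (\ref{e:K}). Among the pairs other than $\{1,2\}$, there are
$2n$ which share a particle with it and $\binom n2$ which do not. By symmetry,
\begin{equation}\label{e:split}
\la\xi,K\xi\ra=2nK_1(\xi)+\binom n2K_2(\xi),
\end{equation}
where $K_1(\xi)=\la\xi,SGS^*_{\{1,3\}}\xi\ra$ and
$K_2(\xi)=\la\xi,SGS^*_{\{3,4\}}\xi\ra$. The first term turns out to be of lower
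order. The second needs a many-particle version of (\ref{e:GN}), with the same
constant and a very small error, and we begin with that.

\subsection{Bounding smoothed local time by kinetic energy}\label{s:GN}

Let $n\ge2$, let $\psi\in H^1((\R^2)^n)$ be symmetric with $\|\psi\|=1$, and let
$(Y_1,\dots,Y_n)$ have density $\rho=|\psi|^2$. Fix $t,L>0$ and put $t'=e^Lt$. We
shall bound $\E p_t(Y_1-Y_2)$ in terms of the Fisher information
\begin{equation}\label{e:I}
I=4\int|\nabla_n\sqrt\rho|^2\le\frac4n\|\nabla\psi\|^2 .
\end{equation}
We may assume that $\rho$ is smooth and positive. Indeed, convolution with
$p_\eta^{\otimes n}$ preserves symmetry and does not increase $I$, and its effect
on $\E p_t(Y_1-Y_2)$ vanishes as $\eta\to0$.

Write $X=Y_n$ and $\cF_k=\sigma(Y_1,\dots,Y_k)$. For $0\le k\le n-1$ let $f_k$ be
the conditional density of $X$ given $\cF_k$, and set
\[
\sigma_k=(\nabla\log f_k)(X),\qquad I_k=\E|\sigma_k|^2,\qquad M_k=\E\|f_k\|^2 .
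\]
Integrating out $Y_{k+1}$ shows that $\sigma_k=\E[\sigma_{k+1}\mid X,\cF_k]$ and
$f_k=\E[f_{k+1}\mid\cF_k]$. Hence $I_k\le I_{n-1}=I$. Applying (\ref{e:GN}) to
$\sqrt{f_k}$ gives
\begin{equation}\label{e:MI}
M_k\le\gamma I_k,\qquad\gamma=\frac1{2a_*},
\end{equation}
and orthogonality of martingale increments gives
\begin{equation}\label{e:incr}
\E|\sigma_{k+1}-\sigma_k|^2=I_{k+1}-I_k,\qquad
\E\|f_{k+1}-f_k\|^2=M_{k+1}-M_k .
\end{equation}

Let $\mu$ be the maximum of $\E p_s(Y_1-Y_2)$ over $s\in[t,t']$, attained at
$s=r$. The drift which replaces the smoothed local time is
\[
v=-\frac12\int_r^{t'}\nabla p_s\,ds,\qquad\text{for which}\qquad\dv v=p_r-p_{t'} .
\]
It is smooth and bounded, with bounded derivatives. By (\ref{a:v}),
\begin{equation}\label{e:v}
\|v\|^2\le\frac L{4\pi},\qquad\E|v(Y_1-Y_2)|^2\le\frac{L\mu}{4\pi} .
\end{equation}
Put $\nu=\mu-(2\pi t')^{-1}$ and fix $0\le k\le n-2$. By exchangeability, and then
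integration by parts in $X$ given $\cF_{k+1}$,
\begin{equation}\label{e:tanaka}
\nu\le\E(\dv v)(X-Y_{k+1})=-\E[v(X-Y_{k+1})\cdot\sigma_{k+1}] .
\end{equation}
This step resembles the exchange in \cite{PRT16}. On the line, with
$v=\frac12\operatorname{sgn}$, the equality in (\ref{e:tanaka}) is the mean of the
It\^o--Tanaka formula for a stationary diffusion.

Let $\tilde f$ be the conditional density of $Y_{k+1}$ given $X$ and $\cF_k$.
Exchanging $X$ and $Y_{k+1}$ shows that $(\tilde f,f_k)$ has the same law as
$(f_{k+1},f_k)$. Since $\sigma_k$ is determined by $X$ and $\cF_k$, the right side
of (\ref{e:tanaka}) equals
\[
-\E[v(X-Y_{k+1})\cdot(\sigma_{k+1}-\sigma_k)]
-\E[(v*(\tilde f-f_k))(X)\cdot\sigma_k]-\E[(v*f_k)(X)\cdot\sigma_k],
\]
where $*$ is now convolution in space. Integrating by parts again, the last term,
with its sign, is
\[
\E\la f_k,(p_r-p_{t'})*f_k\ra\le\E\la f_k,p_r*f_k\ra\le M_k .
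\]
To the first two terms we apply the Cauchy--Schwarz inequality, with
$|v*(\tilde f-f_k)|\le\|v\|\,\|\tilde f-f_k\|$, (\ref{e:incr}) and (\ref{e:v}).
The result is
\begin{equation}\label{e:step}
\nu-M_k\le\Big\{\frac{L\mu}{4\pi}(I_{k+1}-I_k)\Big\}^{1/2}
+\Big\{\frac{LI}{4\pi}(M_{k+1}-M_k)\Big\}^{1/2}.
\end{equation}

Suppose that $\nu>\gamma I$, so that $I<\mu/\gamma$, and define
\[
d_k=2\nu-\gamma I_k-M_k,\qquad0\le k\le n-1 .
\]
This sequence is nonincreasing, and by (\ref{e:MI}) it satisfies
\[
0<2(\nu-\gamma I)\le d_k\le2(\nu-M_k).
\]
Using $(\sqrt a+\sqrt b)^2\le2(a+b)$ in (\ref{e:step}), we obtain
\[
d_k^2\le\frac{2L\mu}{\pi\gamma}(d_k-d_{k+1}),\qquad\text{and so}\qquad
\frac1{d_{k+1}}-\frac1{d_k}\ge\frac{\pi\gamma}{2L\mu} .
\]
Summing over $0\le k\le n-2$ gives $d_{n-1}\le2L\mu/(\pi\gamma(n-1))$. Therefore
\[
\nu-\gamma I\le\varepsilon\mu,\qquad\varepsilon=\frac{2a_*L}{\pi(n-1)} ,
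\]
and this is also true when $\nu\le\gamma I$. If $\varepsilon\le1/2$ it follows
that
\[
\E p_t(Y_1-Y_2)\le\mu\le(1+2\varepsilon)\gamma I+\frac1{\pi t'} .
\]
Multiplying by $\binom n2$ and using (\ref{e:I}) proves the following.

\begin{framed}
\begin{proposition}\label{p:GN}
Let $n\ge2$, $t>0$ and $0<L\le\pi(n-1)/(4a_*)$. For every symmetric
$\psi\in H^1((\R^2)^n)$,
\[
\int\sum_{i<j}p_t(y_i-y_j)|\psi|^2\le
\Big(\frac{n-1}{a_*}+\frac{4L}\pi\Big)\|\nabla\psi\|^2
+\frac{n^2}{2\pi e^Lt}\|\psi\|^2 .
\]
\end{proposition}
\end{framed}

\subsection{Bounding $K$ where the two pairs share a particle}

We use a Schur test with power weights, a tool already used for such operators in
\cite{DFT94}. The Fourier transform of $S^*\xi$ is
$\hat\xi(k_1+k_2,k_3,\dots,k_N)$. Writing $\underline k=(k_4,\dots,k_N)$, we have
\[
|K_1(\xi)|\le\int
\frac{|\hat\xi(k_1+k_2,k_3,\underline k)|\,|\hat\xi(k_1+k_3,k_2,\underline k)|}
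{\frac12\sum_i|k_i|^2}\prod_{i=1}^N\dk k_i .
\]
For $0<s<1$, apply $2ab\le wa^2+w^{-1}b^2$ to the numerator with
$w=|k_3|^{2s}|k_2|^{-2s}$. The two resulting integrals are equal, by the exchange
of $k_2$ and $k_3$. Put $\omega=k_1+k_2$ and $\Sigma=\sum_{i\ge3}|k_i|^2$, drop
$|k_1|^2$ from the denominator, and integrate over $k_2$ using (\ref{a:schur}).
This gives
\[
|K_1(\xi)|\le\frac1{2\sin\pi s}\int|\hat\xi(\omega,k_3,\underline k)|^2
\frac{|k_3|^{2s}}{\Sigma^s}\,\dk\omega\prod_{i\ge3}\dk k_i .
\]
By the symmetry of $\xi$ we may replace $|k_3|^{2s}$ by
$n^{-1}\sum_{i\ge3}|k_i|^{2s}$, which is at most $n^{-s}\Sigma^s$. Hence
$2n|K_1(\xi)|\le n^{1-s}\|\xi\|^2/\sin\pi s$. Finally take $s=1-1/\log n$.

\begin{framed}
\begin{proposition}\label{p:K1}
For $n\ge8$ and all $\lambda>0$, \
$2n|K_1(\xi)|\le\frac e2(\log n)\|\xi\|^2$.
\end{proposition}
\end{framed}

\subsection{Bounding $K$ where the two pairs are disjoint}

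Write $G=\int_0^\infty e^{-\lambda t}P_t\,dt$, and now let
$\underline k=(k_5,\dots,k_N)$. Substitute $k_{1,2}=\frac\omega2\pm q$ and
$k_{3,4}=\frac{\omega'}2\pm q'$; both changes of variables have unit Jacobian.
Then
\[
\la\xi,SP_tS^*_{\{3,4\}}\xi\ra=\int
e^{-t(|\omega|^2/4+|\omega'|^2/4+|\underline k|^2/2)}\,
\overline{\eta(\omega,\omega',\underline k)}\,\eta(\omega',\omega,\underline k)
\,\dk\omega\,\dk\omega'\prod_{i\ge5}\dk k_i,
\]
where
\[
\eta(\omega,\omega',\underline k)=\int e^{-t|q|^2}\,
\hat\xi\big(\omega,\tfrac{\omega'}2+q,\tfrac{\omega'}2-q,\underline k\big)\,\dk q .
\]
The Gaussian weight is symmetric in $\omega$ and $\omega'$. By the Cauchy--Schwarz
inequality we may therefore replace the product of the two factors $\eta$ by
$|\eta(\omega,\omega',\underline k)|^2$.

To return to position space, set $T_\lambda=T+\lambda$ and
$\xi_t=e^{-tT_\lambda/2}\xi$, and define
\[
(\Gamma_t\psi)(z,w,y_3,\dots,y_n)=\int p_t(x)\,
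\psi\big(z,w+\tfrac x2,w-\tfrac x2,y_3,\dots,y_n\big)\,dx .
\]
In Fourier variables, $\Gamma_t$ integrates over the relative momentum $q$ against
$e^{-t|q|^2/2}$. The symbol of $T_\lambda$ is
$\lambda+|\omega|^2/4+|\omega'|^2/4+|q|^2+|\underline k|^2/2$. So we have shown that
\begin{equation}\label{e:K2}
|K_2(\xi)|\le\int_0^\infty\|\Gamma_t\xi_t\|^2\,dt .
\end{equation}
We need two bounds on $\Gamma_t$:
\begin{equation}\label{e:Gamma}
\|\Gamma_t\psi\|^2\le\int p_t(y_1-y_2)|\psi|^2,\qquad
\|\Gamma_t\psi\|^2\le t^{-1/2}\la\psi,T_\lambda^{1/2}\psi\ra .
\end{equation}
The first is Jensen's inequality. The second is the Cauchy--Schwarz inequality in
$q$ with weight $|q|$, together with (\ref{a:int}) and $|q|^2\le T_\lambda$.

Split $\xi_t=\xi_t^++\xi_t^-$, where $\xi_t^+$ is the spectral projection of
$\xi_t$ onto $\{tT_\lambda\ge n^{-6}\}$. Both parts are symmetric in $y$. For
$\xi_t^-$ we use the second bound in (\ref{e:Gamma}). As
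$\int_0^{n^{-6}/E}(E/t)^{1/2}dt=2n^{-3}$ for every $E>0$, it gives
\begin{equation}\label{e:minus}
\binom n2\int_0^\infty\|\Gamma_t\xi_t^-\|^2\,dt\le n^{-1}\|\xi\|^2 .
\end{equation}
For $\xi_t^+$ we use the first bound, and apply Proposition \ref{p:GN} to
$\xi_t^+(z,\cdot)$ for each $z$. We take $L=8\log n$, which is allowed for large
$n$. Since $-\frac12\Delta_y\le T_\lambda$ and
$n^{-6}t^{-1}\|\xi_t^+\|^2\le\la\xi_t^+,T_\lambda\xi_t^+\ra$, this gives
\[
\binom n2\|\Gamma_t\xi_t^+\|^2\le A_n\la\xi_t^+,T_\lambda\xi_t^+\ra,\qquad
A_n=\frac{2n}{a_*}+\frac{64}\pi\log n+1 .
\]
Moreover
\[
\int_0^\infty\la\xi_t^+,T_\lambda\xi_t^+\ra\,dt\le
\int_0^\infty\la\xi,T_\lambda e^{-tT_\lambda}\xi\ra\,dt=\|\xi\|^2 .
\]
By Minkowski's inequality, (\ref{e:K2}) and (\ref{e:minus}), we conclude that
$\binom n2|K_2(\xi)|\le(A_n^{1/2}+n^{-1/2})^2\|\xi\|^2$.

\begin{framed}
\begin{proposition}\label{p:K2}
For all large $n$ and all $\lambda>0$, \
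$\binom n2|K_2(\xi)|\le\big(\frac{2n}{a_*}+C\log n\big)\|\xi\|^2$.
\end{proposition}
\end{framed}

Since $K$ is symmetric, (\ref{e:split}) and Propositions \ref{p:K1} and
\ref{p:K2} give (\ref{e:K}). This completes the proof of Theorem \ref{t:main}.

\section{Examples}\label{s:ex}

Our main example is the critical stochastic heat flow \cite{CSZ23}, normalised as
in \cite{Tsa24}. At time $t>0$ it is a random measure $Z_t$ on $\R^2\times\R^2$.
Write $Z_t(\phi,\psi)$ for the integral of $\phi\otimes\psi$. By
\cite{GQT21,Tsa24}, for bounded, nonnegative and compactly supported $\phi,\psi$,
\[
\E Z_t(\phi,\psi)^N=\la\phi^{\otimes N},Q_t\psi^{\otimes N}\ra ,
\]
with $Q_t=P_t$ when $N=1$. Fix bounded $\phi,\psi\ge0$, neither of them zero
almost everywhere, and assume compact support for $\phi$ only. Thus flat data
$\psi\equiv1$ are allowed. Let $Z=Z_t(\phi,\psi)$. Constants may now depend on
$t,\theta,\phi$ and $\psi$.

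For a lower bound on the moments we may cut $\psi$ off outside a large disc. By
(\ref{e:series}), the kernel of $Q_t=Q_{t/3}^3$ dominates that of
$P_{t/3}Q_{t/3}P_{t/3}$. Both $P_{t/3}\phi$ and $P_{t/3}\psi$ are at least
$c\chi$. So $\E Z^N\ge c^{2N}\la\chi^{\otimes N},Q_{t/3}\chi^{\otimes N}\ra$, and
(\ref{e:thm2}) applies.

For an upper bound, let $Z_i=Z_t(\phi,\mathbf 1_{i+[0,1)^2})$ for
$i\in\mathbb Z^2$. Then $\E Z_i\le Ce^{-c|i|^2}$ and
$\|Z_i\|_{L^{N+1}}\le\|\phi\|e^{t\cE_{N+1}/(N+1)}$. By the inequalities of
Minkowski and H\"older,
\[
\|Z\|_{L^N}\le C\sum_i\|Z_i\|_{L^1}^{1/N^2}\|Z_i\|_{L^{N+1}}^{1-1/N^2}
\le CN^2e^{t\cE_{N+1}/(N+1)} .
\]
With (\ref{e:thm}), these bounds show that $\Lambda_N=\log\E Z^N$ satisfies
$cN^{-1}\le e^{-\kappa N}\Lambda_N\le N^C$ for large $N$.

Tail estimates follow. Let $y$ be large and let $C'$ be a large constant. For
$N=\lfloor\kappa^{-1}(\log y-C'\log\log y)\rfloor$ we have $\Lambda_N\le y$, and
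Markov's inequality gives $\PP(Z>e^y)\le e^{-(N-1)y}$. For
$N=\lceil\kappa^{-1}(\log y+C'\log\log y)\rceil$ we have $\E Z^N\ge2e^{Ny}$, so
\[
1\le\E[Z^N;Z>e^y]\le(\E Z^{N+1})^{N/(N+1)}\,\PP(Z>e^y)^{1/(N+1)} .
\]
Hence $-\log\PP(Z>e^y)\le N\Lambda_{N+1}\le y(\log y)^C$. Finally, suppose that
$\PP(Z>e^y)\le e^{-by\log y}$ for some $b>0$ and all large $y$. Then
$\Lambda_N\le C_be^{N/b}$, because
$\sup_y\{(N+1)y-by\log y\}=be^{(N+1)/b-1}$. This forces $b\le1/\kappa$. We have
proved the following.

\begin{framed}
\begin{theorem}
As $N\to\infty$,
\[
\log\log\E Z^N=\frac{8\pi}{a_*}N+O(\log N).
\]
Moreover $-\log\PP(Z>x)\le\log x\,(\log\log x)^C$ for all large $x$, and
\[
\liminf_{x\to\infty}\frac{-\log\PP(Z>x)}{\log x\,\log\log x}=\frac{a_*}{8\pi} .
\]
\end{theorem}
\end{framed}

For comparison, the earlier moment bound $\exp(e^{CN^2})$ gives only
$-\log\PP(Z>x)\ge c\log x\sqrt{\log\log x}$.

A second example is the Bose gas with a Gaussian attraction. Let $0<a<a_*$ and
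$c=\frac\pi4\min\{a_*^{-1},a^{-1}-a_*^{-1}\}$. Proposition \ref{p:GN} with
$L=c(n-1)$ shows that, on symmetric functions,
\[
-\Delta-\frac a{n-1}\sum_{i<j}p_t(y_i-y_j)\ge-\frac{an}\pi
\qquad\text{whenever }t\ge e^{-c(n-1)} .
\]
For this potential, the stability studied in \cite{LNR17,NR20,JV25} therefore
holds down to ranges exponentially small in $n$.

\section*{Appendix}

We collect the explicit integrals used above. For $\lambda>e^\theta$,
\begin{equation}\label{a:j}
\int_0^\infty e^{-\lambda t}j(t)\,dt=\int_0^\infty(e^\theta/\lambda)^w\,dw
=\frac1{\log\lambda-\theta} .
\end{equation}
In polar coordinates, for $\lambda,t,\Sigma>0$ and $0<s<1$,
\begin{gather}
\int\frac{\dk q}{(|q|^2+\lambda)^2}=\frac1{4\pi\lambda},\qquad
\int\frac{e^{-t|q|^2}}{|q|}\,\dk q=\frac1{4\sqrt{\pi t}},\label{a:int}\\
\int\frac{2\,\dk k}{|k|^{2s}(|k|^2+\Sigma)}=\frac{\Sigma^{-s}}{2\sin\pi s} .
\label{a:schur}
\end{gather}

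For the drift $v$ of Section \ref{s:GN}, note that
$|\nabla p_s(x)|=|x|p_s(x)/s$ and $\int_0^\infty|x|^2p_s(x)\,ds/s=1/\pi$ for
$x\ne0$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{a:v}
|v(x)|^2\le\frac1{4\pi}\int_t^{t'}p_s(x)\,\frac{ds}s .
\end{equation}

Lastly, for $f=\chi^{\otimes N}$ the function $h=D^{-1}SGf$ equals
\[
4\pi\int_0^\infty\!\!\int_0^\infty e^{-\lambda(r+s)}j(s)\,e^{-sT}SP_rf\,dr\,ds .
\]
Keep only $r,s\le1/\lambda$. For large $\lambda$, $SP_rf\ge2^{-N}$ when all
arguments lie in the disc of radius $3/4$. Hence $e^{-sT}SP_rf\ge4^{-N}$ when they
all lie in the disc of radius $1/2$. Also
\[
\int_0^{1/\lambda}j(s)\,ds=\int_0^\infty\frac{(e^\theta/\lambda)^w}{\Gamma(w+1)}\,dw
\ge\frac{e^\theta}\lambda ,
\]
since $\Gamma(w+1)\le1$ on $[0,1]$. On the latter set we therefore have
\begin{equation}\label{a:h}
h\ge4\pi e^{\theta-2}\,4^{-N}\lambda^{-2} .
\end{equation}

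\end{document}
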